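\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newtheorem{Rq}{Remark}
\newtheorem{Ex}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Mean-field limit from deterministic configurations]{Mean-field limit from deterministic configurations for Lévy-driven Coulomb particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative mean-field limit for Newtonian particles with singular forces and Lévy noise in the velocities, with no probabilistic assumption on the initial state. In dimension three it covers the repulsive Coulomb force without cutoff, for Brownian noise and for every non-degenerate $\alpha$-stable noise with $\alpha>3/2$. The particles may start from any bounded configuration with positions separated at the scale $N^{-1/3}$, and nothing else is required of the velocities. Without noise this statement is false. For noises with finite moments we also treat attractive and non-potential forces, regularized at an arbitrarily small polynomial scale. The proof adds to the system a twin of one particle and controls its influence by the entropy dissipation of the others. For independent data and pure-jump noise of order $\alpha\in(1,2)$ with finite variance, the same argument gives propagation of chaos for repulsive forces of size $|x|^{-\gamma}$, $1<\gamma<d+\frac12-\frac1\alpha$. This includes the Coulomb force in every dimension $d\geq3$.
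\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Z^1,Z^2,\dots$ be independent copies of a Lévy process $Z$ in $\R^d$, $d\geq2$, with generator $L$. Given a force $K$ that behaves like $|x|^{-\gamma}$ at the origin, we study the particle system
\begin{equation}\label{PS}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=\frac1N\sum_{j\neq i}K_N(X^i_t-X^j_t)\,dt+dZ^i_t,\qquad 1\le i\le N,
\end{equation}
where $K_N$ is either $K$ itself or a regularization of $K$ at a very small scale. The Coulomb and Newton forces have $\gamma=d-1$. The empirical measure $\mu^N_t=\frac1N\sum_i\delta_{(X^i_t,V^i_t)}$ is expected to approach the law $f_t$ of the McKean-Vlasov process
\begin{equation}\label{MV}
dX_t=V_t\,dt,\qquad dV_t=(K*\rho_t)(X_t)\,dt+dZ_t,\qquad \rho_t=\mathrm{Law}(X_t).
\end{equation}
This law solves $\partial_tf+v\cdot\nabla_xf+(K*\rho)\cdot\nabla_vf=L^*f$. In the Coulomb case this is the Vlasov-Poisson-Fokker-Planck system, or its fractional analogue.

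Cavallazzi \cite{C1} obtained rates of weak propagation of chaos for interacting stable Ornstein-Uhlenbeck processes from a Kolmogorov equation on the space of measures. He proposed to extend such estimates to general Lévy-driven systems under mild assumptions on the coefficients, and pursued this in \cite{C2}. Kinetic systems with stable noise and singular kernels are treated in \cite{HJMRZ}, with a mollified interaction.

Two things are wanted from a mean-field theorem: that it reach the physical forces, and that it ask little of the initial state. For Lipschitz forces the second point was settled by Braun and Hepp \cite{BH} and Dobrushin \cite{D}, who need only the convergence of $\mu^N_0$. Hauray and Jabin \cite{HJ1,HJ2} treated well-distributed deterministic configurations when $\gamma<1$. For the Coulomb force, deterministic data are covered by the theorem of Duerinckx and Serfaty \cite[Appendix]{S}, provided that the limit stays monokinetic.

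On the first point there has been rapid progress for random data, after results with cutoff such as \cite{LP}. For Brownian noise, Bresch, Jabin and Soler \cite{BJS} introduced weighted $L^q$ estimates on the BBGKY hierarchy. Building on them, Feng and Wang \cite{FW} and Jiang and Wu \cite{JW1} reached repulsive forces with $\gamma<1+d/2$, and \cite{JW2} covers arbitrary time intervals. The duality and approximate-flow methods of \cite{BDJ,DJ1,DJ2} need no noise, and \cite{DJ2} announces the attractive three-dimensional case with Brownian noise. He and Lin \cite{HL} derived the repulsive three-dimensional Vlasov-Poisson system for short times, with neither noise nor cutoff. All these works start from an absolutely continuous $N$-particle law that is a product, or whose marginals obey bounds of product type. They say nothing about a prescribed configuration, such as the lattices and cold beams used in simulations.

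Our main result, Theorem \ref{main}, removes this restriction in the presence of noise. Take for instance $d=3$ and $K_N=K=x/|x|^3$, and let $Z$ be Brownian or $\alpha$-stable with $\alpha>3/2$. Then, for \emph{every} initial configuration with
\[
|x_i|+|v_i|\le A,\qquad |x_i-x_j|\geq A^{-1}N^{-1/3}\quad(i\neq j),
\]
and every bounded Lipschitz function $\varphi$, we have
\[
\sup_{t\le T}\ \E\Big|\int\varphi\,d(\mu^N_t-f_t)\Big|\le C\big(N^{-\theta}+W_1(\mu^N_0,f_0)^{\theta}\big)
\]
for some $\theta>0$. The velocities may be chosen so that every particle is aimed at a neighbour. Example \ref{nonoise} shows that such data defeat the mean-field limit when $Z=0$, so this is a regularization by noise. We prove more: a typical particle is nearly independent, in total variation, of the $N-1$ others taken together. As far as we know, the result is new even for Brownian noise. For independent data and pure-jump noise of finite variance, Theorem \ref{iid} reaches repulsive forces with $\gamma<d+\frac12-\frac1\alpha$.

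The method is as follows. We add to \eqref{PS} a \emph{twin} of particle $i$. It has the same initial law and its own noise, and it interacts with every particle except $i$. We show that the enlarged system is close to the product of the original system and a particle moving in the mean field. Under this product law, singular forces are integrated against a known density, whatever the other $N$ particles do. We therefore never estimate the probability of a multiple collision. The enlarged system is symmetric in the two twins, so what we prove for the added particle holds for particle $i$. This symmetry replaces exchangeability.

The main difficulty is the force exerted by the twin on the others. For pure-jump noise it cannot be removed by Girsanov's theorem, and the dissipation controls only $\alpha/2<1$ derivatives. Lemma \ref{absorb} splits the velocity derivative between two dissipations: that of the distance being estimated, and that of the entropy of the original system.

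Several ingredients have precedents. Comparing a system with one in which some particles are decoupled is the cavity idea of statistical mechanics. Jabir, Talay and Tomašević \cite{JTT} used it for singular diffusions, through partial Girsanov transforms. The Fisher information of the $N$-particle law serves as an a priori bound in Fournier, Hauray and Mischler \cite{FHM}, and its fractional version in Salem \cite{Sa}. The exchange of the twins is in the spirit of Stein's exchangeable pairs.

Section \ref{S2} states the main theorem and collects preliminary bounds. Section \ref{S3} proves a stability inequality for the twin system. We apply it to deterministic data in Section \ref{S4} and to independent data in Section \ref{S5}. The density estimates are proved in Appendix \ref{App}.

\medskip
\noindent\textbf{Notations}
\begin{itemize}
\item[-] $z=(x,v)$ is a point of $\R^{2d}$, and $B(y,r)$ is an open ball of $\R^d$.
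\item[-] $\|\cdot\|_1$ is the $L^1$ norm or the total variation norm, and $W_1$ is the Wasserstein distance.
\item[-] $W^{\infty,1}$ (resp.\ $C^\infty_b$) is the space of smooth functions that are integrable (resp.\ bounded) together with all their derivatives.
\item[-] $P_t\mu$ is the law of $(x+tv+\int_0^tZ_s\,ds,\ v+Z_t)$ when $(x,v)$ has law $\mu$ and is independent of $Z$.
\item[-] $\ell_t=t^{1+1/\alpha}$ and $G_\ell(x)=\ell^{-d}(1+|x|/\ell)^{-d-1}$.
\item[-] If $F$ is a law on $(\R^{2d})^N$, then $F^{-i}$ is its marginal on the variables other than $z_i$. In $f\otimes F^{-i}$, the factor $f$ is the law of $z_i$.
\item[-] $C$ and $\theta$ are positive constants that may vary between lines. They depend neither on $N$ nor on the initial configuration.
\end{itemize}

\section{Mean-field limit from deterministic configurations}\label{S2}

\subsection{Assumptions and main result}

Fix $T>0$, $\alpha\in(1,2]$, $D\in(1,d]$, $\gamma>0$ and $A\geq1$. Let $\nu$ be the Lévy measure of $Z$. We always assume that $\E|Z_1|<\infty$ and that the following holds.

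\medskip
\noindent\textbf{(ND)} If $\alpha=2$, the Gaussian part of $Z$ is non-degenerate. If $\alpha<2$, then in polar coordinates $y=s\vt$,
\[
\nu(dy)\ \geq\ \nu_\alpha(dy):=\1_{s\le r_0}\,s^{-1-\alpha}\,ds\,\Sigma(d\vt),
\]
where $r_0>0$ and $\Sigma$ is a finite measure on the sphere such that $\int\vt\otimes\vt\,\Sigma(d\vt)$ is invertible.

\medskip
This allows stable, tempered stable and truncated stable processes, which may be asymmetric or cylindrical. We consider two classes of forces.

\medskip
\noindent\textbf{(R)} \emph{Repulsive Riesz force, no cutoff.} We have $\gamma>1$ and $K_N=K=c_0x/|x|^{\gamma+1}$ with $c_0>0$. Moreover $\E|Z_1|^\beta<\infty$ for some $\beta\in(1,2]$ with $\beta\geq2-2/D$.

\medskip
\noindent\textbf{(G)} \emph{General force.} We have $|K(x)|\le A|x|^{-\gamma}$. The kernel $K_N\in C_b^\infty$ equals $K$ for $|x|\geq N^{-1/A}$ and satisfies $|K_N(x)|\le A\min(|x|^{-\gamma},N^A)$. All moments of $Z_1$ are finite.

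\medskip
In \textbf{(G)} no sign, symmetry or potential structure is assumed. Since $A$ is arbitrary, the cutoff may be any negative power of $N$.

The system starts from deterministic points $z_i=(x_i,v_i)$, which depend on $N$. Set $\lambda=N^{-1/D}$, and call a label $i$ \emph{isolated} if $|x_i-x_j|\geq\lambda/A$ for all $j\neq i$.

\medskip
\noindent\textbf{(I)} We have $|z_i|\le A$ for all $i$, and
\begin{equation}\label{frost}
\mu^N_0\big(B(y,r)\times\R^d\big)\le Ar^D\qquad\text{for all }y\in\R^d,\ r\geq\lambda.
\end{equation}
Under \textbf{(G)}, every label is isolated. Under \textbf{(R)}, all but $N^{1-1/A}$ labels are isolated, and $N^{-2}\sum_{i\neq j}|x_i-x_j|^{1-\gamma}\le A$.

\begin{Def}\label{def}
Let $0\le\sigma<1-1/\alpha$, and let $E$ be a measurable vector field such that $[E]_\sigma:=\sup_{0<t\le T,\,x}t^\sigma|E_t(x)|$ is finite. For a probability measure $\mu$ on $\R^{2d}$, we write $f^{E,\mu}$ for the solution of
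\begin{equation}\label{mild}
f_t=P_t\mu-\int_0^tP_{t-s}\dv_v(E_sf_s)\,ds
\end{equation}
(see Proposition \ref{lin}), and $f^{E,z}$ when $\mu=\delta_z$. A \emph{solution of the mean-field equation} on $[0,T]$ is a curve $f=f^{E,f_0}$ such that $E_t=K*\rho_t$, where $\rho_t$ is the $x$-marginal of $f_t$.
\end{Def}

By Itô's formula, this includes the marginal laws of any weak solution of \eqref{MV} with bounded field. Let $F_t$ be the law of \eqref{PS} at time $t$.

\begin{Thm}\label{main}
Assume \textbf{(ND)}, \textbf{(I)}, either \textbf{(R)} or \textbf{(G)}, and
\begin{equation}\label{gam}
\gamma<\gamma_*:=\frac{\alpha(D+1)-1}{\alpha+1}.
\end{equation}
Let $f_0$ be a probability measure on $\{|z|\le A\}$ that satisfies the bound \eqref{frost} for all $r>0$. Let $f=f^{E,f_0}$ solve the mean-field equation on $[0,T]$, and set $w=W_1(\mu_0^N,f_0)$. There are $C,\theta>0$, independent of $N$ and of $(z_i)$, such that for all $t\le T$
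\begin{equation}\label{res1}
\frac1N\sum_{i=1}^N\big\|F_t-f^{E,z_i}_t\otimes F_t^{-i}\big\|_1\le C(N^{-\theta}+w^\theta),
\end{equation}
and, for every $1$-Lipschitz function $\varphi$ with $|\varphi|\le1$,
\begin{equation}\label{res2}
\E\Big|\int\varphi\,d(\mu_t^N-f_t)\Big|\le C(N^{-\theta}+w^\theta).
\end{equation}
\end{Thm}

\begin{Rq}
Every limit $f_0$ of configurations satisfying \textbf{(I)} has the required properties, and Lemma \ref{pot} gives a solution on some interval $[0,T]$. Since the constants are uniform, the theorem applies by conditioning to any random configuration that satisfies \textbf{(I)} and is independent of the noises, however its particles are correlated.
\end{Rq}

For $d=D=3$ and $\gamma=2$, condition \eqref{gam} reads $\alpha>3/2$, and the moment condition in \textbf{(R)} reads $\beta\geq4/3$. Separation at the scale $N^{-1/3}$ implies the counting and energy bounds in \textbf{(I)}, with a larger $A$. This gives the following case.

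\begin{Cor}[Coulomb and Newton forces]
Let $d=3$, $|z_i|\le A$ and $|x_i-x_j|\geq N^{-1/3}/A$ for $i\neq j$. Let $f$ be as in Theorem \ref{main}. Then \eqref{res1} and \eqref{res2} hold in each of the following cases.
\begin{enumerate}
\item $K_N=K=x/|x|^3$, and $Z$ is a Brownian motion or a non-degenerate $\alpha$-stable process with $\alpha>3/2$.
\item $K=-x/|x|^3$ is regularized as in \textbf{(G)}, and $Z$ is a Brownian motion or a non-degenerate exponentially tempered $\alpha$-stable process with $\alpha>3/2$.
\end{enumerate}
\end{Cor}

\begin{Ex}[The noise is needed]\label{nonoise}
Let $d=3$, $K_N=x/|x|^3$, $Z=0$ and $N=2n^3$. At each site of $n^{-1}\mathbb Z^3\cap[0,1)^3$, centre a pair of particles at rest, at mutual distance $1/N$. Run the dynamics until time $s=1/(8n)$.

While all particles stay within $1/(4n)$ of their sites, the force on a particle from the other pairs is $O(1)$. The centre of a pair then has velocity $O(s)$, and its relative position satisfies $y''=2y/(N|y|^3)+O(1)$. Hence $\frac12|y'|^2+2/(N|y|)=2+O(s)$, and $(|y|^2/2)''\geq1$ for large $n$. So the particles do stay near their sites, $|y(s)|\geq s$, and all speeds at time $s$ equal $1+o(1)$.

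Now reverse the velocities. The new configuration is bounded and separated at the scale $N^{-1/3}$. Its speeds are $1+o(1)$, yet all particles are at rest after the time $s\to0$. Thus $\mu^N_t$ cannot converge, uniformly in $t$, to a weakly continuous curve.
\end{Ex}

\begin{Rq}
We do not claim that $\gamma_*$ or $\theta$ is optimal. In particular, Theorem \ref{main} leaves open the three-dimensional Coulomb force with $\alpha\le3/2$, and the Newton force with no regularization at all.
\end{Rq}

\subsection{Preliminary study of the limit and of the particle system}

\begin{Prop}\label{lin}
Let $\kappa=1-1/\alpha-\sigma>0$ and $[E]_\sigma,[E']_\sigma\le B$. Let $\mu,\mu'$ be probability measures on $\{|z|\le A\}$.
\begin{enumerate}
\item Equation \eqref{mild} has a unique solution that is bounded in total variation. For $t>0$ it is a probability density, and $f^{E,\mu}_t=\int f_t^{E,z}\mu(dz)$.
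\item There are positive measures $m_t$ on $\R^d$, of mass at most $C$ and independent of $E,E',\mu$, such that $M^\mu_t(x):=\int(G_{\ell_t}*m_t)(x-y-tv)\,\mu(dy,dv)$ satisfies
\begin{gather*}
\int(1+|v|)\big(f^{E,\mu}_t+t^{1/\alpha}|\nabla_vf^{E,\mu}_t|\big)\,dv\le M_t^\mu,\\
\int|f^{E,\mu}_t-f^{E',\mu}_t|\,dv\le[E-E']_\sigma\,M^\mu_t.
\end{gather*}
\item $\|f_t^{E,\mu}-f_t^{E',\mu}\|_1\le C\int_0^t\!\int s^{-1/\alpha}|E_s-E'_s|\,M^\mu_s\,dx\,ds$.
\item Let $w=W_1(\mu,\mu')\le1$. For $t\geq w^{1/3}$ we have $\|f^{E,\mu}_t-f^{E,\mu'}_t\|_1\le Cw^{\kappa/3}$. For all $t\le T$, the same bound holds for the integral of this difference against any $1$-Lipschitz function bounded by $1$.
\end{enumerate}
\end{Prop}

This is proved in Appendix \ref{App}. The next lemma explains the exponent $\gamma_*$. In time $t$, free transport can focus a mass of order $t^D$ on one point, and the noise spreads this mass over a distance $\ell_t$.

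\begin{Lem}\label{pot}
Let $\lambda\geq0$, and let $\mu$ be a probability measure on $\{|z|\le A\}$ that satisfies the bound \eqref{frost} for $r\geq\lambda$. For $0<s<D$, $y\in\R^d$ and $r>0$,
\begin{equation}\label{potb}
\int_{B(y,r)}M_t^\mu\le C(r+t+\lambda)^D,\qquad\int\frac{M^\mu_t(x)}{|x-y|^{s}}\,dx\le C\big(1+(t+\lambda)^D\ell_t^{-s}\big).
\end{equation}
Under \eqref{gam}, every $f_0$ as in Theorem \ref{main} generates a solution of the mean-field equation on some interval $[0,T_0]$.
\end{Lem}

\begin{proof}
The image of $\mu$ under $(x,v)\mapsto x+tv$ gives mass at most $C(r+t+\lambda)^D$ to balls of radius $r$. Convolution with a finite measure preserves this, which is the first bound. Splitting $G_{\ell_t}$ into dyadic annuli and using $\ell_t\le Ct$, we also get $M^\mu_t\le C(t+\lambda)^D\ell_t^{-d}$. So the $M_t^\mu$-mass of $B(y,r)$ is at most
\[
C\min\big\{1,\ r^D+(t+\lambda)^D\min(1,r/\ell_t)^d\big\}.
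\]
Integration against $r^{-s-1}dr$ gives the second bound.

Condition \eqref{gam} says that $\sigma_1:=(\gamma(1+1/\alpha)-D)_+<1-1/\alpha$, and it implies $\gamma<D$. Take $\sigma\in(\sigma_1,1-1/\alpha)$ and consider the map $E\mapsto K*\int f^{E,f_0}dv$ on the ball $\{[E]_\sigma\le1\}$ of fields on $(0,T_0]$. By Proposition \ref{lin}(2) and \eqref{potb} with $\lambda=0$, its size and its Lipschitz constant are at most $CT_0^{\sigma-\sigma_1}$. It has a fixed point when $T_0$ is small.
\end{proof}

For the Riesz force, write $K=-\nabla W$ with $W=c_0|x|^{1-\gamma}/(\gamma-1)$. Composing $W$ with a smooth concave truncation gives even potentials $W^\eta\in C^\infty_b$ such that $W^\eta=W$ for $|x|\geq\eta$, $0\le W^\eta\le W$ and $|\nabla W^\eta|\le|K|$. We denote the mean speed by
\[
\VV(t)=\frac1N\sum_j\E|V^j_t|.
\]

\begin{Lem}\label{energy}
Assume $\E|Z_1|^\beta<\infty$ with $\beta\in(1,2]$. Start \eqref{PS} at time $\tau$ from distinct positions, with the force $-\nabla U$, where $U=W$ or $U=W^\eta$. Set
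\[
Y^2=N+\sum_j|V^j|^2+\frac1N\sum_{j\neq k}U(X^j-X^k).
\]
The solution is global and, uniformly in $\eta$,
\begin{equation}\label{speed}
\VV(t)\le CN^{-1/2}\big(\E Y_\tau^\beta+Nt\big)^{1/\beta},\qquad \tau\le t\le T.
\end{equation}
For fixed $N$, the solutions for $W^\eta$ and $W$ coincide on $[\tau,T]$ with probability tending to $1$ as $\eta\to0$.
\end{Lem}

\begin{proof}
The Hamiltonian part of the dynamics preserves $Y$. As a function of the velocities, $Y^\beta$ has a bounded Hessian and a $(\beta-1)$-Hölder gradient, uniformly in $N$ and in the positions. The centred part of each noise therefore contributes at most $C$ to the generator applied to $Y^\beta$. The means of the noises contribute at most $C\sqrt NY^{\beta-1}\le CY^\beta$ in total.

So $e^{-Ct}(Y_t^\beta+N)$ is a nonnegative local supermartingale. It is almost surely bounded on $[\tau,T]$. When $U=W$, this excludes collisions and explosion, and gives the last claim. It also gives $\E Y_t^\beta\le C(\E Y_\tau^\beta+Nt)$, and $\VV\le N^{-1/2}\E Y$.
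\end{proof}

\section{The twin system and a stability inequality}\label{S3}

\subsection{Absorbing a force in the dissipation}

For $\eps\in(0,1]$ and $H,R\geq0$, set
\[
\Theta(H,R)=\max_{|\phi|\le1}\Big(\phi\,(H-R)-\frac\eps2\phi^2R\Big).
\]
This function is convex, Lipschitz, and $C^1$ away from the origin. It satisfies
\begin{equation}\label{theta}
|H-R|-\tfrac\eps2R\le\Theta(H,R)\le|H-R|.
\end{equation}
From now on $\phi$ denotes the maximizer, with $\phi=0$ at the origin, and $\psi=-\phi-\eps\phi^2/2$. Then $\Theta=\phi H+\psi R$, $|\psi|\le3/2$, and $\nabla\Theta=(\phi,\psi)$ away from the origin.

For a function $R\geq0$ on $\R^d$, define
\[
I(R)=\iint\big|\sqrt{R(v+y)}-\sqrt{R(v)}\big|^2\nu_\alpha(dy)\,dv\quad(\alpha<2),\qquad I(R)=\int|\nabla\sqrt R|^2\quad(\alpha=2).
\]
Finally, set $p_\alpha=2\alpha/(3\alpha-2)\in[1,2)$.

\begin{Lem}\label{absorb}
Let $H,R\in W^{2,1}(\R^d)$ be nonnegative, and let $\DD=-\int(\phi\,L^*H+\psi\,L^*R)\,dv$. Then $\DD\geq0$. For all $k\in\R^d$, $t\in(0,T]$ and $p\in[p_\alpha,2]$,
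\begin{equation}\label{abs}
\Big|\int\psi\,k\cdot\nabla R\,dv\Big|\le\DD+\frac C\eps\big(|k|\,t^{1-1/\alpha}\big)^p\Big(I(R)+\frac1t\int R\Big).
\end{equation}
\end{Lem}

\begin{proof}
\textbf{Step 1: Lower bound on $\DD$.} A constant drift in $L$ contributes nothing to $\DD$, because $\int\nabla\Theta(H,R)=0$. A jump $y$ at unit rate contributes
\[
\int\big[\Theta(H,R)(v)-\phi(v+y)H(v)-\psi(v+y)R(v)\big]dv\geq\frac\eps2\int R(v)|\phi(v+y)-\phi(v)|^2dv.
\]
Indeed, the function maximized in the definition of $\Theta$ is $\eps R$-concave. On $W^{2,1}$, the operator $L^*$ is the strong $L^1$ limit of generators made of a drift and a finite jump measure: keep the jumps with $|y|>h$, and replace the Gaussian part by second differences of step $h$. Increments of $\psi$ are at most twice those of $\phi$. Hence
\begin{equation}\label{diss}
\iint R(v)|\psi(v+y)-\psi(v)|^2\,\nu(dy)\,dv\le8\DD/\eps .
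\end{equation}
If $\alpha=2$ we obtain in the same way, for each vector $\vt$ of an orthonormal basis diagonalizing the covariance,
\begin{equation}\label{diss2}
\limsup_{h\to0}h^{-2}\int R(v)|\psi(v+h\vt)-\psi(v)|^2dv\le C\DD/\eps.
\end{equation}

\textbf{Step 2: One direction.} Put $m=\int R$ and $u=\sqrt R$. For a unit vector $\vt$, let
\begin{gather*}
g(s)=\int\psi(v+s\vt)R(v)\,dv,\\
\mathsf a(s)^2=\int R(v)|\psi(v+s\vt)-\psi(v)|^2dv,\qquad\mathsf b(s)^2=\int|u(v+s\vt)-u(v)|^2dv.
\end{gather*}
Then $g$ is $C^1$, $g'(0)=-\int\psi\,\vt\cdot\nabla R$, and
\begin{equation}\label{first}
|g(s)-g(0)|\le3\sqrt m\,\min(\mathsf a(s),\mathsf b(s)).
\end{equation}
A change of variables gives
\[
g(2s)-2g(s)+g(0)=\int\big[\psi(v+2s\vt)-\psi(v+s\vt)\big]\big[R(v)-R(v+s\vt)\big]dv.
\]
Factor the second bracket as $(u(v)+u(v+s\vt))(u(v)-u(v+s\vt))$. Multiplied by $u(v+s\vt)$, the first bracket has $L^2$ norm $\mathsf a(s)$. Multiplied by $u(v)$, it has norm at most $\mathsf a(2s)+\mathsf a(s)$. Therefore
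\begin{equation}\label{second}
|g(2s)-2g(s)+g(0)|\le(2\mathsf a(s)+\mathsf a(2s))\,\mathsf b(s).
\end{equation}
With $Q(s)=(g(s)-g(0))/s$, we have for every $h>0$
\[
g'(0)\log2=\int_h^{2h}Q(s)\frac{ds}s-\int_0^h\big(Q(2s)-Q(s)\big)\frac{ds}s .
\]
Suppose $\alpha<2$ and $2h\le r_0$. Let $\mathsf A_\vt$ and $\mathsf B_\vt$ be the norms of $\mathsf a$ and $\mathsf b$ in $L^2((0,r_0),s^{-1-\alpha}ds)$. By \eqref{first}, \eqref{second} and the Cauchy-Schwarz inequality,
\begin{equation}\label{dir}
|g'(0)|\le Ch^{\alpha/2-1}\sqrt m\,\min(\mathsf A_\vt,\mathsf B_\vt)+Ch^{\alpha-1}\mathsf A_\vt\mathsf B_\vt .
\end{equation}

\textbf{Step 3: Choice of the scale.} Set $\varkappa=|k|t^{1-1/\alpha}$ and $J=I(R)+m/t$. Let $\alpha<2$. By \textbf{(ND)}, we can write $k=\int\vt\,(\vt\cdot k')\,\Sigma(d\vt)$ with $|k'|\le C|k|$. Integrate \eqref{dir} against $\Sigma$, with $h=\frac12r_0(t/T)^{1/\alpha}\zeta$ and $\zeta\in(0,1]$. By \eqref{diss},
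\[
\Big|\int\psi\,k\cdot\nabla R\Big|\le C\varkappa\,\zeta^{\alpha/2-1}\sqrt{J\min(\DD/\eps,J)}+C\varkappa\,\zeta^{\alpha-1}\sqrt{J\DD/\eps}.
\]
If $\varkappa\le1$, the choice $\zeta=1$ gives the bound $\DD+C\varkappa^2J/\eps$. If $\varkappa>1$, take $\zeta=\varkappa^{-2/(3\alpha-2)}$. Then $\varkappa\zeta^{\alpha/2-1}=(\varkappa\zeta^{\alpha-1})^2=\varkappa^{p_\alpha}$, and we get $\DD+C\varkappa^{p_\alpha}J/\eps$.

For $\alpha=2$, \eqref{diss2} and \eqref{first} with $s\to0$ bound the left-hand side by $C\varkappa\sqrt{J\min(\DD/\eps,J)}$. This gives the same two bounds, with $p_2=1$. Since $\min(\varkappa^2,\varkappa^{p_\alpha})\le\varkappa^p$, \eqref{abs} follows.
\end{proof}

\subsection{The stability inequality}

In the rest of this section, the system \eqref{PS} runs on $[\tau,T]$, $\tau\geq0$, with a kernel $\widetilde K\in C_b^\infty$. It starts from independent particles with densities $h_1,\dots,h_N\in C_c^\infty$, which need not be equal. Its density is $F_t$.

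For fixed noise paths, the flow is a volume-preserving diffeomorphism. Its derivatives and those of its inverse have deterministic bounds. So $F_t$ is bounded in $W^{\infty,1}$, for fixed $N$ and $\widetilde K$. The same holds for the other densities introduced below. Define
\[
\II(t)=\frac1N\sum_{j=1}^N\II_j(t),
\]
where $\II_j(t)$ is obtained by applying $I$ to $F_t$ in the variable $v_j$ and integrating in all other variables.

\begin{Lem}\label{fisher}
Suppose that $\|h_j\|_\infty\le N^C$, that the $h_j$ are supported in a fixed ball, and that $\VV\le N^C$ on $[\tau,T]$. Then $\int_\tau^T\II(t)\,dt\le C\log N$ for $N\geq2$.
\end{Lem}

\begin{proof}
Let $U(a)=(a+\iota)\log(a+\iota)-\iota\log\iota$ with $\iota\in(0,1)$. The transport part of the equation preserves $\int U(F_t)$. For the noise we argue as in Step 1 above, using $a\log(a/b)-a+b\geq(\sqrt a-\sqrt b)^2$. This gives
\[
\int_\tau^T\sum_j\II_j^\iota(t)\,dt\le C\Big(\int U(F_\tau)-\int U(F_T)\Big),
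\]
where $\II_j^\iota$ is defined with $F_t+\iota$ in place of $F_t$.

Now $a\log a\le U(a)\le a\log(a+1)+a$, so $\int U(F_\tau)\le CN\log N$. The relative entropy of $F_T$ with respect to the probability density proportional to $\prod_j(1+|z_j|)^{-2d-1}$ is nonnegative. By Jensen's inequality,
\[
-\int F_T\log F_T\le CN+(2d+1)\sum_j\E\log\big(1+|(X^j_T,V^j_T)|\big)\le CN\log N.
\]
Let $\iota\to0$ and apply Fatou's lemma.
\end{proof}

Let $\widetilde E_t$ be a field that is bounded in $C^\infty_b$ uniformly in $t$. Let $f_1,\dots,f_N$ solve
\[
\partial_tf_i+v\cdot\nabla_xf_i+\widetilde E\cdot\nabla_vf_i=L^*f_i,
\]
starting at time $\tau$ from probability densities in $W^{\infty,1}$ with a finite first moment.

\begin{Def}[Twin system]
For $1\le i\le N$, add to the system a particle with label $0$. It has initial density $h_i$ and a noise $Z^0$, both independent of everything else. It interacts through $\widetilde K/N$, in both directions, with each $j\notin\{0,i\}$, and does not interact with $i$. Let $H^i_t$ be the density of these $N+1$ particles, and set
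\[
e_i(t)=\|H^i_t-f_i(t)\otimes F_t\|_1,\qquad e(t)=\frac1N\sum_ie_i(t).
\]
\end{Def}

The density $H^i$ is symmetric in $(z_0,z_i)$. Hence $f_i(z_0)F(\dots,z_i,\dots)$ is within $2e_i$ of $f_i(z_i)F(\dots,z_0,\dots)$ in $L^1$. Integration in $z_0$ gives
\begin{equation}\label{swap}
\|F_t-f_i(t)\otimes F_t^{-i}\|_1\le2e_i(t).
\end{equation}

We shall sometimes discard configurations in which the twin is close to another particle. For $r>0$, let $\chi_r=\chi_1(\cdot/r)$, where $\chi_1:\R^d\to[0,1]$ is smooth, vanishes on $B(0,1)$ and equals $1$ outside $B(0,2)$. For $r=0$, let $\chi_0=1$. Set
\begin{gather*}
\widetilde K_r=\widetilde K\1_{|x|\geq r},\qquad k_r(x)=\max(|\widetilde K_r(x)|,|\widetilde K_r(-x)|),\qquad\chi^i=\prod_{j\notin\{0,i\}}\chi_r(x_0-x_j),\\
\omega_i=\int(1-\chi^i)\,f_i\otimes F,\qquad\rho_i=\int f_i\,dv,\qquad g_i=\int|\nabla_vf_i|\,dv,\qquad n_i=\int(1+|v|)f_i\,dv.
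\end{gather*}
A bar denotes the average over $i$. For $\delta\in(0,1]$ and $p\in[p_\alpha,2]$, define
\begin{align*}
a(t)&=\big\|(1+k_r^{1+\delta})*\bar g\big\|_\infty,\\
b(t)&=N^{1-p}\,t^{p(1-1/\alpha)}\big\|k_r^p*\bar\rho\big\|_\infty,\\
c(t)&=\int|\widetilde K_r*\bar\rho-\widetilde E|\,\bar g\,dx+\frac1N\max_i\|k_r*g_i\|_\infty+N(1+\VV)\big\||\nabla\chi_r|*\bar n\big\|_\infty.
\end{align*}
Apart from the mean speed $\VV$, these quantities involve only the one-particle densities $f_i$.

\begin{Thm}[Stability inequality]\label{stab}
For $\tau\le s\le t\le T$ and $\eps\in(0,1]$,
\[
e(t)\le C\Big(e(s)+\bar\omega(s)+\eps+\int_s^t\Big[a\,\big(e+N^{-\frac\delta{1+\delta}}\big)+c+\frac b\eps\Big(\II+\frac1u\Big)\Big]du\Big),
\]
where the functions under the integral are evaluated at time $u$, and $C$ depends only on $d$, $T$ and \textbf{(ND)}.
\end{Thm}

\begin{proof}
\textbf{Step 1: Evolution of the distance.} Fix $i$ and let $R=\chi^if_i\otimes F$. The factor $\chi^i$ depends only on the positions, so it commutes with the noise. If $\mathbf b$ is the drift of the twin system, then
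\[
\partial_tH^i+\mathbf b\cdot\nabla H^i=\sum_{j=0}^NL^*_jH^i,\qquad\partial_tR+\mathbf b\cdot\nabla R=\sum_{j=0}^NL^*_jR+S_1+S_2+S_3.
\]
With sums over $j\notin\{0,i\}$, the source terms satisfy
\begin{gather*}
S_1=\chi^iF\Big(\frac1N\sum_j\widetilde K_r(x_0-x_j)-\widetilde E(x_0)\Big)\cdot\nabla_vf_i,\qquad S_2=\frac1N\sum_j\widetilde K_r(x_j-x_0)\cdot\nabla_{v_j}R,\\
|S_3|\le(f_i\otimes F)\sum_j|v_0-v_j|\,|\nabla\chi_r(x_0-x_j)|.
\end{gather*}
We could write $\widetilde K_r$ for $\widetilde K$ because $\chi^i$ vanishes where they differ. The field $\mathbf b$ is divergence-free and has linear growth, so the chain rule gives
\begin{equation}\label{evol}
\frac d{dt}\int\Theta(H^i,R)=-\sum_{j=0}^N\DD_j+\int\psi\,(S_1+S_2+S_3).
\end{equation}
Here $\DD_j\geq0$ is the quantity $\DD$ of Lemma \ref{absorb} in the variable $v_j$, integrated in the other variables.

The terms $S_1$ and $S_2$ have integral zero, so $\omega_i(t)\le\omega_i(s)+\int_s^t\|S_3\|_1$. By \eqref{theta},
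\[
\int\Theta(H^i,R)\le e_i+\omega_i,\qquad e_i\le\int\Theta(H^i,R)+\omega_i+\eps.
\]
It remains to bound the average over $i$ of the source terms in \eqref{evol}. Since $|v_0-v_j|\le(1+|v_0|)(1+|v_j|)$, the average of $\|S_3\|_1$ is at most the last term of $c$.

\textbf{Step 2: The force exerted by the twin.} Apply Lemma \ref{absorb} in the variable $v_j$, with $k=\widetilde K_r(x_j-x_0)/N$. Neither $k$ nor $\chi^if_i$ depends on $v_j$. After integrating in the other variables, summing in $j$ and averaging in $i$, we get
\[
\frac1N\sum_i\Big(\int\psi S_2-\sum_j\DD_j\Big)\le\frac C\eps\,N^{-p}t^{p(1-1/\alpha)}\|k_r^p*\bar\rho\|_\infty\sum_{j=1}^N\Big(\II_j+\frac1t\Big)=\frac{Cb}\eps\Big(\II+\frac1t\Big).
\]
Because $F$ does not depend on $i$, the average over $i$ is taken before the supremum over $x_j$. This is why $\bar\rho$ appears rather than the much more concentrated $\rho_i$.

\textbf{Step 3: The force felt by the twin.} Let $\xi_j(x)=\widetilde K_r(x-X^j)-\widetilde K_r*\rho_j(x)$ and $\bar\xi=\frac1N\sum_{j=1}^N\xi_j$. The average of $\|S_1\|_1$ is at most $\E\int|\bar\xi|\,\bar g$ plus the first two terms of $c$. The second of these accounts for the missing index $j=i$.

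Let $\iota=N^{-\delta/(1+\delta)}$ and $\mathsf u(y)=y/\max(|y|,\iota)$. Then $|\mathsf u|\le1$, $\mathsf u$ is $\iota^{-1}$-Lipschitz, and $|y|\le\iota+\mathsf u(y)\cdot y$. Therefore
\[
|\bar\xi|\le\iota+\frac1N\sum_j\mathsf u\big(\bar\xi-\xi_j/N\big)\cdot\xi_j+\frac{2}{(N\iota)^\delta}\,\frac1N\sum_j|\xi_j|^{1+\delta}.
\]
Since $(N\iota)^{-\delta}=\iota$, the first and last terms contribute at most $C\iota a$ after integration against $\bar g$.

The random variable $\int\mathsf u(\bar\xi-\xi_j/N)\cdot\xi_j\,\bar g\,dx$ is bounded by $2a$. It has mean zero under $f_j\otimes F^{-j}$, because $\bar\xi-\xi_j/N$ does not involve particle $j$. By \eqref{swap}, its mean under $F$ is at most $4ae_j$. Thus $\E\int|\bar\xi|\,\bar g\le Ca(e+\iota)$. Averaging \eqref{evol} over $i$ and integrating in time completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S4}

We may assume that $N$ is large and $w\le1$.

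\medskip
\textbf{Step 1: Parameters.} Let $q=\gamma(1+1/\alpha)-1+1/\alpha$, so that \eqref{gam} reads $q<D$. We also have $p_\alpha\gamma_*\le D$, since this inequality reduces to $2\alpha(\alpha-1)\le D(\alpha+2)(\alpha-1)$. Choose
\begin{itemize}
\item[-] $D'$ with $\max(q,1)<D'<D$;
\item[-] $p\in[p_\alpha,2]$ with $p>1$ and $p\gamma<D$;
\item[-] $\delta\in(0,1]$ such that $\gamma'=\gamma(1+\delta)$ satisfies $\gamma'<D$ and $\gamma'(1+1/\alpha)-D'<1-1/\alpha$.
\end{itemize}
Increasing the exponent $\sigma<1-1/\alpha$ of Definition \ref{def} if necessary, we assume $\sigma\geq\gamma'(1+1/\alpha)-D'$. Set
\[
\kappa=1-1/\alpha-\sigma,\qquad t_1=N^{-1/D'},\qquad r_1=\lambda/(8A).
\]
Note that $t_1/\lambda$ is a negative power of $N$.

\medskip
\textbf{Step 2: Reduction to smooth densities and kernels.} Let $\lambda_0=\min(r_1,\frac14\min_{i\neq j}|x_i-x_j|)$. By \textbf{(I)}, $\lambda_0\geq N^{-C}$. Let $K'\in C^\infty_b$ be bounded by $N^C$ and equal to $K_N$ for $|x|\geq\lambda_0$. Take $\tau=N^{-C'}<t_1$ with $C'$ large.

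Since $\E\sup_{s\le\tau}|Z_s|\le C\sqrt\tau$, with probability at least $1-1/N$ all the noises are bounded by $1/4$ on $[0,\tau]$. On this event the system with kernel $K'$ satisfies $|V^i-v_i|\le1/2$ and $|X^i-x_i|\le\lambda_0/2$ up to time $\tau$, so it coincides with \eqref{PS}. By Duhamel's formula and \eqref{grad}, its law at a time $t\le\tau$ is within $CN\|K'\|_\infty\tau^{1-1/\alpha}$ of the law without interaction. Hence
\[
\Big\|F_t-\bigotimes_iP_t\delta_{z_i}\Big\|_1\le C/N,\qquad t\le\tau.
\]
Together with Proposition \ref{lin}(3), this proves \eqref{res1} for $t\le\tau$.

Multiply $P_\tau\delta_{z_i}$ by a smooth cutoff and normalize. For large $C'$ this gives densities $h_i\in C_c^\infty$, supported in $\{|x-x_i|\le\lambda_0,\ |v-v_i|\le1\}$, with
\[
\|h_i\|_\infty\le N^C,\qquad\|h_i-P_\tau\delta_{z_i}\|_1\le N^{-2}.
\]
By the Markov property, we may restart the system at time $\tau$ from $\bigotimes h_i$, at a cost $C/N$ in total variation.

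Under \textbf{(G)}, put $\widetilde K=K_N$. Under \textbf{(R)}, put $\widetilde K=-\nabla W^\eta$, with $\eta\le N^{-1/A}$ so small that this costs at most $1/N$ (Lemma \ref{energy}). From now on $F_t$ is the law of this modified system. In both cases $|\widetilde K|\le C|x|^{-\gamma}$, and $\widetilde K=K$ for $|x|\geq N^{-1/A}$.

Write $M_t=M_t^{\mu^N_0}$. Let $\widetilde E_t=0$ for $t\le\tau$, and let $\widetilde E_t$ be a mollification of $E_t$ in $x$ for $t>\tau$. Then $[\widetilde E]_\sigma\le[E]_\sigma$. By dominated convergence, we can choose the mollifier so that
\begin{equation}\label{moll}
\int_\tau^T\!\!\int t^{-1/\alpha}|\widetilde E-E|\,M_t\,dx\,dt\le1/N.
\end{equation}
Let $f_i=f^{\widetilde E,z_i}$. We are now in the setting of Section \ref{S3}, with $e(\tau)\le N^{-2}$. Proposition \ref{lin} gives
\begin{equation}\label{env}
\bar\rho\le\bar n\le M_t,\qquad\bar g\le t^{-1/\alpha}M_t,\qquad\frac1N\sum_i\|f_i(t)-f_t^{E,z_i}\|_1\le CN^{-\theta}.
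\end{equation}

\medskip
\textbf{Step 3: The mean speed.} We claim that $\VV\le N^C$ on $[\tau,T]$, and that
\begin{equation}\label{V}
\VV(t)\le C\Lambda\quad\text{for }t\le t_1,\qquad\text{where }\Lambda=(\lambda/t_1)^{1/2}.
\end{equation}
Under \textbf{(R)}, the energy bound in \textbf{(I)} and the choice of $\lambda_0$ give $Y_\tau^2\le CN$. Both claims follow from \eqref{speed}, because $(Nt_1)^{1/\beta}\le N^{(1-1/D)/\beta}\le N^{1/2}$.

Under \textbf{(G)}, we have $|V^j_t|\le CN^A+|Z^j_t-Z^j_\tau|$, which gives the first claim. Since $Z$ has all moments, the increments of all the noises on $[\tau,t_1]$ are bounded by $\Lambda$, except on an event whose probability decays faster than any power of $N$. That event contributes $O(1)$ to $\VV$.

Outside it, as long as $|X^j-x_j|\le2r_1$ for all $j$, we have $|X^j-X^k|\geq|x_j-x_k|/2$. The forces are then bounded by $C$, by \eqref{frost} and $\gamma<D$. So $|V^j|\le C\Lambda$ and $|X^j-x_j|\le r_1+C\Lambda t_1<2r_1$. By continuity this persists until $t_1$, and \eqref{V} follows.

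In particular, Lemma \ref{fisher} applies and gives
\begin{equation}\label{budget}
\int_\tau^T\big(\II(t)+1/t\big)\,dt\le C\log N.
\end{equation}

\medskip
\textbf{Step 4: The interval $[\tau,t_1]$.} We apply Theorem \ref{stab} with $r=r_1$. If $i$ is isolated, then $\chi^i=1$ on the support of $h_i\otimes F_\tau$. Hence $\bar\omega(\tau)\le N^{-1/A}+N^{-2}$.

Here $t\le\lambda$, so by \eqref{potb} the $M_t$-mass of a ball of radius $r'\geq r_1$ is at most $C(r')^D$. Since $\gamma'<D$ and $p\gamma<D$, it follows that
\[
\|k_r^{1+\delta}*M_t\|_\infty+\|k_r^p*M_t\|_\infty\le C,\qquad\big\||\nabla\chi_r|*M_t\big\|_\infty\le\frac C{N\lambda}.
\]
Also $k_r/N\le C\lambda^{D-\gamma}\le C$. With \eqref{env} and \eqref{V}, we obtain
\[
a\le Ct^{-1/\alpha},\qquad b\le CN^{1-p},\qquad\int_\tau^{t_1}c\le Ct_1^\kappa+C(t_1/\lambda)^{1/2}.
\]
Take $\eps=N^{(1-p)/2}$. By \eqref{budget} and Gronwall's lemma, $e\le CN^{-\theta}$ on $[\tau,t_1]$.

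\medskip
\textbf{Step 5: The interval $[t_1,T]$.} We now apply Theorem \ref{stab} with $r=0$, so that $\bar\omega$ and the last term of $c$ vanish. For $t\geq t_1$ we have $(t+\lambda)^D\le C(t^D+1/N)\le Ct^{D'}$. So \eqref{potb} gives
\begin{equation}\label{late}
\big\||x|^{-\gamma'}*(M_t+M_t^{f_0})\big\|_\infty\le Ct^{-\sigma},\qquad\big\||x|^{-p\gamma}*M_t\big\|_\infty\le C(1+t^{D'}\ell_t^{-p\gamma}).
\end{equation}
Thus $a\le Ct^{\kappa-1}$, which is integrable on $(0,T)$, and
\[
b\le CN^{1-p}(1+t^{D'-pq})\le C\big(N^{1-p}+N^{-p(1-q/D')}\big).
\]
By Proposition \ref{lin}(2) with $\mu=\delta_{z_i}$, the second term of $c$ is at most
\[
CN^{-1}t^{-1/\alpha}\ell_t^{-\gamma}=CN^{-1}t^{-1-q}.
\]
Its integral over $[t_1,T]$ is at most $CN^{-1+\max(q,1)/D'}$.

The first term of $c$ is always at most $Ct^{\kappa-1}$, so the times $t\le w^{1/3}$ contribute at most $Cw^{\kappa/3}$ to its integral. For $t\geq w^{1/3}$, \eqref{env} and Proposition \ref{lin}(4) give $\|\bar\rho-\rho_t\|_1\le C(N^{-\theta}+w^{\kappa/3})$. By \eqref{late} and Hölder's inequality,
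\begin{align*}
|\widetilde K*\bar\rho-E_t|&\le|(\widetilde K-K)*\bar\rho|+|K*(\bar\rho-\rho_t)|\\
&\le Ct^{-\sigma}\big(N^{-\gamma\delta/A}+\|\bar\rho-\rho_t\|_1^{\delta/(1+\delta)}\big).
\end{align*}
With \eqref{moll}, this yields $\int_{t_1}^Tc\le C(N^{-\theta}+w^\theta)$.

Choose for $\eps$ a small negative power of $N$. Theorem \ref{stab}, \eqref{budget} and Gronwall's lemma give $e\le C(N^{-\theta}+w^\theta)$ on $[t_1,T]$. Now \eqref{res1} follows from \eqref{swap} and \eqref{env}.

\medskip
\textbf{Step 6: The empirical measure.} Return to the original system. Let $\Delta$ be the left-hand side of \eqref{res1}, and let $\varphi_i=\varphi(X^i_t,V^i_t)-\int\varphi\,df_t^{E,z_i}$. The variable $\varphi_i\cdot\frac1N\sum_{j\neq i}\varphi_j$ is bounded by $4$, and it is centred under $f^{E,z_i}_t\otimes F_t^{-i}$. Hence
\[
\E\Big|\int\varphi\,d\big(\mu^N_t-f_t^{E,\mu^N_0}\big)\Big|^2\le4\Delta+4/N.
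\]
Together with Proposition \ref{lin}(4), this proves \eqref{res2}.\qed

\section{Propagation of chaos for independent data and pure-jump noise}\label{S5}

When the initial law has a bounded density, there is no focusing, and the same inequality reaches much stronger singularities.

\begin{Thm}\label{iid}
Assume \textbf{(ND)} with $\alpha\in(1,2)$, and $\E|Z_1|^2<\infty$. Let $K_N=K=c_0x/|x|^{\gamma+1}$ with $c_0>0$ and
\[
1<\gamma<d+\frac12-\frac1\alpha.
\]
Let $f_0$ be a bounded probability density with compact support, and let $F_0=f_0^{\otimes N}$. The mean-field equation has a solution for short times. If $f$ is a solution on $[0,T]$, there are $C,\theta>0$ such that the $k$-particle marginals $F_t^{(k)}$ satisfy
\[
\sup_{t\le T}\|F_t^{(k)}-f_t^{\otimes k}\|_1\le CkN^{-\theta},\qquad1\le k\le N.
\]
\end{Thm}

\begin{proof}
Since $\int f_0(x-tv,v)\,dv\le C$, we have $M_t^{f_0}\le C$. As $\gamma<d$, local existence follows as in Lemma \ref{pot}, with $\sigma_1=0$.

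Let $p=p_\alpha>1$. The upper bound on $\gamma$ reads $p\gamma-d<(p-1)(d-1)$. We can therefore choose $\zeta>1/(d-1)$ with $\zeta(p\gamma-d)<p-1$. Set $r=N^{-\zeta}$, and take $\delta\in(0,1]$ with $\gamma(1+\delta)<d$.

Let $h\in C_c^\infty$ be a mollification of $f_0$ with $\|h-f_0\|_1\le N^{-2}$. Then $M_t^h\le C$ as well. At a cost $C/N$ in total variation, we replace $F_0$ by $h^{\otimes N}$, and $K$ by $\widetilde K=-\nabla W^\eta$ with $\eta<r$ small enough. Let $\tau=0$. Obtain $\widetilde E$ by truncating $E$ near $t=0$ and mollifying it in $x$, so that \eqref{moll} holds with $M_t=M^h_t$. Let $f_i=f^{\widetilde E,h}$ for all $i$. Then
\[
e(0)=0,\qquad\bar\omega(0)\le CNr^d,\qquad\|f_i(t)-f_t\|_1\le C/N.
\]
Since $\E Y_0^2\le CN$, Lemma \ref{energy} with $\beta=2$ gives $\VV\le C$, and Lemma \ref{fisher} applies. Because $M_t^h$ is bounded in $L^1\cap L^\infty$,
\begin{gather*}
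a\le Ct^{-1/\alpha},\qquad b\le Ct^{p(1-1/\alpha)}N^{1-p}r^{-(p\gamma-d)_+}\log N,\\
\int_0^Tc\le C\big(r^{d-\gamma}+N^{-\delta/(1+\delta)}+Nr^{d-1}\big).
\end{gather*}
By the choice of $\zeta$, the quantities $\bar\omega(0)$, $\int_0^Tc$ and $\int_0^Tb\,(\II+1/t)$ are at most $CN^{-\theta}$. Theorem \ref{stab} and Gronwall's lemma give $e\le CN^{-\theta}$, with a smaller $\theta$.

All the $e_i$ are equal here. Taking marginals in \eqref{swap} gives $\|F_t^{(k)}-f_t\otimes F_t^{(k-1)}\|_1\le CN^{-\theta}$ for every $k\le N$. The result follows by induction on $k$.
\end{proof}

\appendix

\section{Estimates on the density of a kinetic Lévy process}\label{App}

We first bound the density $\mathsf p_t$ of $P_t\delta_0$. We use the standard splitting of the jumps at the scale $t^{1/\alpha}$, as in \cite[Appendix A]{C1}.

\begin{Lem}\label{free}
For $0<t\le T$ we have $\mathsf p_t\in W^{\infty,1}$, and there is a measure $\Pi_t$ of mass at most $C$ such that
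\[
(1+|v|)\big(\mathsf p_t+t^{1/\alpha}|\nabla_v\mathsf p_t|+\ell_t|\nabla_x\mathsf p_t|\big)\le(G_{\ell_t}\otimes G_{t^{1/\alpha}})*\Pi_t .
\]
\end{Lem}

\begin{proof}
Write $Z=Z'+Z''$ with independent summands. If $\alpha=2$, let $Z'$ be the Gaussian part. Otherwise, let $Z'$ be the centred pure-jump process whose Lévy measure is $\nu_\alpha$ restricted to $|y|\le r_0(t/T)^{1/\alpha}$. By scaling, the law of $(\ell_t^{-1}\int_0^tZ'_s\,ds,\ t^{-1/\alpha}Z'_t)$ does not depend on $t$. Its characteristic function is $\exp\int_0^1\Psi(s\xi+\xi')\,ds$, where $\Psi$ is smooth and its derivatives grow at most polynomially.

Use $1-\cos u\geq u^2/3$ for $|u|\le1$ on the jumps with $|y|\le1/|\xi|$. With \textbf{(ND)}, this gives $\operatorname{Re}\Psi(\xi)\le-C^{-1}\min(|\xi|^2,|\xi|^\alpha)$. The characteristic function is therefore a Schwartz function, and so is the density. Now $\mathsf p_t$ is the convolution of the rescaled density with the law of $(\int_0^tZ''_s\,ds,Z''_t)$. Since $\E|Z''_t|\le C$, the bound follows.
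\end{proof}

The kernel of $P_t$ is $\mathsf p_t(x'-x-tv,v'-v)$. So for a vector measure $J$ and probability measures $\mu,\mu'$,
\begin{equation}\label{grad}
\|P_t\dv_vJ\|_1\le Ct^{-1/\alpha}\|J\|_1,\qquad\|P_t(\mu-\mu')\|_1\le Ct^{-2}W_1(\mu,\mu').
\end{equation}

\begin{proof}[Proof of Proposition \ref{lin}]
Uniqueness follows from \eqref{grad} and Gronwall's lemma with the kernel $(t-s)^{-1/\alpha}s^{-\sigma}$. For existence, set $s_0=0$, $s_{n+1}=t$ and $u_k=s_k-s_{k-1}$, and consider
\begin{equation}\label{series}
f^{E,z}_t=\sum_{n\geq0}(-1)^n\int_{0<s_1<\dots<s_n<t}P_{u_{n+1}}(E_{s_n}\cdot\nabla_vP_{u_n})\cdots(E_{s_1}\cdot\nabla_vP_{u_1})\,\delta_z\,ds .
\end{equation}

To estimate its $v$-gradient, bound $|E_{s_k}|$ by $Bu_k^{-\sigma}$ and each kernel by its absolute value. Let $(y_k,\eta_k)$ be the argument of $\nabla_v\mathsf p_{u_k}$. The final position and velocity are
\[
x+tv+\sum_k\big(y_k+(t-s_k)\eta_k\big)\qquad\text{and}\qquad v+\sum_k\eta_k.
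\]
The velocity weight in (2) is at most $(1+A)\prod_k(1+|\eta_k|)$. After integration in the final velocity, we thus get a convolution of $n+1$ measures on $\R^d$, translated by $x+tv$.

By Lemma \ref{free}, the $k$-th measure is bounded by the convolution of $G_{\ell_{u_k}}$ with a measure of mass $Cu_k^{-1/\alpha}$. For the longest interval, $u_k\geq t/(n+1)$, so $G_{\ell_{u_k}}\le(n+1)^{2d}G_{\ell_t}$. The $n$-th term is therefore bounded by the translate of $G_{\ell_t}$ convolved with a measure of mass at most
\[
C^{n+1}(n+1)^{2d}\int u_{n+1}^{-1/\alpha}\prod_{k\le n}u_k^{\kappa-1}\,ds\le\frac{C^{n+1}\,t^{n\kappa-1/\alpha}}{\Gamma(n\kappa+1-1/\alpha)}.
\]
This measure depends on neither $z$ nor $E$, and the masses sum to at most $Ct^{-1/\alpha}$. The series itself is estimated in the same way, without the factor $u_{n+1}^{-1/\alpha}$. Its $n$-th term is $n$-linear in $E$, which gives the bound on $f^{E,z}-f^{E',z}$. Integration against $\mu$ proves (2), and the series solves \eqref{mild}.

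If $E$ is bounded and Lipschitz in $x$, uniqueness identifies $f^{E,z}_t$ with the law of the corresponding stochastic equation. In general, approximate $E$ almost everywhere by such fields and use dominated convergence in \eqref{series}. This proves (1).

The difference $J=f^{E,\mu}-f^{E',\mu}$ satisfies
\[
J_t=-\int_0^tP_{t-s}\dv_v(E'_sJ_s)\,ds-\int_0^tP_{t-s}\big((E_s-E'_s)\cdot\nabla_vf^{E,\mu}_s\big)\,ds.
\]
So (3) follows from (2), \eqref{grad} and Gronwall's lemma.

For (4), let $s_*=w^{1/3}$. By (3), replacing $E$ by $E\1_{t>s_*}$ changes both solutions by at most $Cs_*^\kappa$. For $t\le s_*$ the new solutions are $P_t\mu$ and $P_t\mu'$, whose $W_1$ distance is at most $Cw$. For $t\geq s_*$, Gronwall's lemma and \eqref{grad} bound their $L^1$ distance by $C\|P_{s_*}(\mu-\mu')\|_1\le Cw^{1/3}$.
\end{proof}

\end{document}
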